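# Static black hole lattices on every spherical space form, and non-toric positive Einstein four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every spherical space form, with sufficiently many balls removed, carries a static vacuum metric with positive cosmological constant. The solutions have no axial symmetry, and they converge to Einstein's static dust universe as the number of horizons grows. This determines exactly which closed orientable 3-manifolds arise by capping off the horizons of a static solution. It also gives positive Einstein metrics on $\#_n(S^2\times S^2)$, for all large $n$, which have one-dimensional isometry group and collapse to the round 3-sphere.

## 1. Introduction

A *static triple* $(M,\mathsf g,u)$ is a compact connected Riemannian 3-manifold with boundary, together with a function $u$ that is positive inside, vanishes on $\partial M$, and satisfies
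$$u\,\mathrm{Ric}=\nabla^2u+u\,\mathsf g,\qquad \Delta u=-u .$$
We have normalized $\Lambda=1$. The components of $\partial M$ are the *horizons*. The constant value of $|\nabla u|$ on a horizon is its *surface gravity*. The classification of static triples is a problem going back to Boucher, Gibbons and Horowitz [5].

**Previous results.**

* When Borghini and Mazzieri [4] proved their conditional uniqueness theorem (see also [3]), the known examples were de Sitter, Schwarzschild–de Sitter and Nariai, up to quotients.
* Dias, Gibbons, Santos and Way [9] found static binaries numerically. LeFloch and Rozoy [12] and McCormick [16] constructed solutions with several small black holes on an axis.
* Ozuch [17], Li and Sun [13], Broder and Lafuente [6], and Chu and Stern [7] constructed positive Einstein metrics on connected sums of $S^2\times S^2$. Ozuch's metrics give static triples with arbitrarily many horizons. They have free cyclic quotients and collapse to a 2-disc.
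* Ambrozio [1, Theorem B] proved that an orientable static triple has finite fundamental group and spherical horizons. By elliptization it is a spherical space form with balls removed; see also [10].

To my knowledge, all known static triples have an axisymmetric universal cover, and the orientable ones have cyclic fundamental group. Likewise, all known simply connected positive Einstein 4-manifolds are toric or Kähler.

**Theorem A.** *Let $(Y,\bar g)=S^3/\Gamma$ be a spherical space form of curvature $1$, and let $q\ge1$. There is $k_0=k_0(Y,q)$ with the following property. Let $k\ge k_0$, and let $m_1,\dots,m_k>0$ satisfy*
$$\max m_j\le q\min m_j,\qquad 4\pi\textstyle\sum m_j=\mathrm{Vol}(Y).$$
*Then there are disjoint balls $B(x_j,m_j/2)\subset Y$ whose complement $M$ carries a static triple $(M,\mathsf g,u)$ such that:*

1. *The $j$-th horizon has surface gravity $1/(4m_j)$.*
2. *The universal cover of $(M,\mathsf g)$ has finite isometry group.*
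3. *As $k\to\infty$, we have $4\pi\sum m_j\delta_{x_j}\rightharpoonup dV_{\bar g}$ and*
$$|\mathsf g-\bar g|+|u-1|\le o(1)+\frac{C}{k\,\mathrm{dist}(\cdot,\{x_j\})}.$$

Since $u$ can be rescaled, any sufficiently long list of surface gravities with ratios at most $q$ occurs. Item 3 says that Einstein's static universe, with dust density $1/4\pi$, is a limit of exactly static vacuum spacetimes. These are static versions of the black hole lattices of Lindquist and Wheeler [14]. Combining Theorem A with Ambrozio's theorem gives a classification.

**Corollary B.** *For a closed connected orientable 3-manifold $Y$, the following are equivalent:*

* *$Y$ minus $k$ balls carries a static triple for some $k\ge1$;*
* *this holds for all large $k$;*
* *$Y$ is diffeomorphic to a spherical space form.*

**Theorem C.** *For every $Y=S^3/\Gamma$ and all large $k$, there is a closed 4-manifold $(X_k,g)$ with $\mathrm{Ric}=g$, fundamental group $\Gamma$ and Euler characteristic $2k$, whose universal cover has one-dimensional isometry group. As $k\to\infty$, it converges to $(Y,\bar g)$ in the Gromov–Hausdorff sense. For $Y=S^3$, we have $X_k=\#_{k-1}(S^2\times S^2)$.*

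The number $k_0$ is not made explicit. Uniqueness of simply connected triples with one or two horizons is not addressed here.

**Method.** We glue in $k$ Schwarzschild black holes of mass about $1/k$. There are two main difficulties.

First, $Y$ is not a vacuum solution, and the black holes change the linearized operator at leading order. We compute this "strange term" with oscillating test functions, following Cioranescu and Murat [8].

Second, there are $3k$ balancing conditions and no explicit balanced configuration. We make the reduction exactly variational and minimize over configurations. Collisions are excluded by a version of Lieb's separation argument for Coulomb systems.

## 2. Conventions

The static equations say that $g=\mathsf g+u^2d\tau^2$ satisfies $\mathrm{Ric}=g$. Until the proof of Theorem C, all four-dimensional tensors are invariant under $\tau\mapsto\pm\tau+c$.

Near the $j$-th horizon we give $\tau$ the period $8\pi m_j$ and collapse the circles over the horizon. Regularity always refers to the resulting smooth 4-manifold. The periods need not agree, because invariant tensors do not see them. A smooth metric automatically has surface gravity $1/(4m_j)$.

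We integrate against $u\,dV_{\mathsf g}$. Integration by parts then has no horizon terms, and elliptic theory works as on a closed manifold. Put
$$\delta^*\omega=\tfrac12\mathcal L_\omega g,\qquad \mathsf Bh=-\operatorname{div}h+\tfrac12d\operatorname{tr}h,\qquad (h,h')=\int\langle h,h'\rangle-\tfrac12\operatorname{tr}h\operatorname{tr}h'.$$
Then
$$\int\langle\mathsf Bh,\omega\rangle=(h,\delta^*\omega),\qquad 2\mathsf B\delta^*=\nabla^*\nabla-\mathrm{Ric}.\tag{2.1}$$

Write $\mathring h$ for the trace-free part of $h$. Let $\mathcal R$ be the block-diagonal part of $h\mapsto R_{acbd}h^{cd}$, relative to the splitting into pure-trace and trace-free tensors. The omitted blocks are linear in the trace-free Ricci tensor. Set
$$P=\nabla^*\nabla-2\mathcal R.$$
This operator is symmetric for $(\cdot,\cdot)$. If $\mathrm{Ric}=cg$, the linearization of $\mathrm{Ric}-cg$ is $\frac12P-\delta^*\mathsf B$.

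## 3. The Schwarzschild model

For $y\in\mathbb R^3$ with $r=|y|\ge\frac12$, put $\hat y=y/r$ and
$$g_S=\Big(1+\frac1{2r}\Big)^4dy^2+u^2d\tau^2,\qquad u=\frac{2r-1}{2r+1},\qquad R=r\Big(1+\frac1{2r}\Big)^2.$$
Components refer to the orthonormal frame obtained by rescaling $\partial_{y^a}$ and $\partial_\tau$. Let $C^{l,\alpha}_\sigma$ be the weighted Hölder space of tensors of size $O(r^\sigma)$. Let $\dot H^1$ be the completion of the compactly supported tensors in the norm $\|\nabla h\|_{L^2}$. Hardy's inequality $\|h/r\|_{L^2}\le C\|\nabla h\|_{L^2}$ holds on $\dot H^1$.

On invariant tensors, $P$ is asymptotic to the Laplacian of $\mathbb R^3$. We use these standard facts [2, 15]:

* $P$ is Fredholm of index zero as a map $\dot H^1\to\dot H^{-1}$ and as a map $C^{2,\alpha}_{-1/2}\to C^{0,\alpha}_{-5/2}$.
* $P:C^{2,\alpha}_{1/2}\to C^{0,\alpha}_{-3/2}$ is Fredholm, and its cokernel consists of decaying kernel elements.
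* A kernel element of size $O(r^{1/2})$ is a constant plus $O(r^{-1/2})$.

The same facts hold after symmetric, compactly supported, finite-rank perturbations, and for $\nabla^*\nabla$ on vector fields.

For $e\in\mathbb R^3$, the function $f_e=(R-1)\,e\cdot\hat y$ is harmonic. Thus $K_e=\nabla^2f_e=O(r^{-2})$ is trace-free, with $\mathsf BK_e=0$ and $PK_e=0$. It represents a translation of the black hole. The axisymmetric case of the next lemma is in [16].

**Lemma 1.** *Every decaying solution of $Ph=0$ is some $K_e$.*

*Proof.* Both $\operatorname{tr}h$ and $\mathsf Bh$ decay and are annihilated by $\nabla^*\nabla$, so they vanish. Hence $h$ solves the linearized static vacuum equations. We linearize Israel's argument [11].

Let dots denote variations along $h$. Subtract the Lie derivative along the smooth field $\dot u\nabla u/|\nabla u|^2$. Then remove the mixed terms by a field tangent to the level sets, found by integration from $u=0$. This makes $h$ a variation of metrics $N^2du^2+\sigma_u+u^2d\tau^2$.

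Put $\psi=N^{-1/2}$. Let $\mathsf H$ be the mean curvature and $\mathring{\mathrm{II}}$ the trace-free second fundamental form of the level sets. The vacuum equations give $\mathsf H=-2\psi\psi_u$ and
$$\psi_{uu}-\frac{\psi_u}u=\frac{\Delta_\sigma N+N|\mathring{\mathrm{II}}|^2}{2\psi},\qquad \operatorname{div}_\sigma\mathring{\mathrm{II}}=\tfrac12d\mathsf H+\frac{d\psi^2}{u},\qquad \mathrm{scal}_\sigma=\frac{2\mathsf H}{Nu}+\frac{\mathsf H^2}2-|\mathring{\mathrm{II}}|^2 .$$
In the background, $\psi=1/R=(1-u^2)/2$. The first equation therefore linearizes to
$$\dot\psi_{uu}-\dot\psi_u/u+\psi^{-2}\Delta_{S^2}\dot\psi=0 .$$
Smoothness gives $\dot\psi=0$ at $u=0$, and the decay of $h$ gives $\dot\psi=O(r^{-1/2})$. By the maximum principle, $\dot\psi=0$.

The variation of $\mathring{\mathrm{II}}$ is now a trace-free, divergence-free tensor on $S^2$, so it vanishes. Hence $R^{-2}\dot\sigma$ is independent of $u$. It preserves the curvature of $S^2$ to first order, so it is a Lie derivative.

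Thus the original $h$ equals $\mathcal L_Vg_S$ for a smooth $V$. Integrating $\nabla^2V=\mathrm{Rm}*V+O(|\nabla h|)$ along rays shows that $V$ is a rotation plus $O(r^{1/2})$. Discard the rotation. Since $\nabla^*\nabla V=\mathsf Bh=0$, the field $V$ tends to a constant $e$. The maximum principle gives $V=\nabla f_e$. ∎

Multiply the three coordinate tensors $K_e$ by a nonnegative radial cutoff supported in $r\le1$, and normalize them. This gives $L^2$-orthonormal tensors $\kappa_1,\kappa_2,\kappa_3$ with $(\kappa_n,K_e)=c_0e_n$, where $c_0>0$. Set
$$L_Sh=Ph+\textstyle\sum_n(h,\kappa_n)\kappa_n .$$

**Lemma 2.** *The operator $L_S$ is an isomorphism $\dot H^1\to\dot H^{-1}$ and $C^{2,\alpha}_{-1/2}\to C^{0,\alpha}_{-5/2}$. It maps $C^{2,\alpha}_{1/2}$ onto $C^{0,\alpha}_{-3/2}$. Its kernel there consists of one tensor $H_a$ for each constant tensor $a$, and*
$$H_a=a+r^{-1}\theta_a(\hat y)+O(r^{-2}),\qquad \frac1{4\pi}\int_{S^2}\theta_a=-\frac43\,\mathring a .\tag{3.1}$$

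*Proof.* Suppose $h$ decays and $L_Sh=0$. Pairing with $K_e$ gives $(h,\kappa_n)=0$, and Lemma 1 then gives $h=0$. This proves the mapping properties.

The tensors $H_a$ are explicit.

* For $a=dy^2+d\tau^2$, take $H_a=g_S$.
* For spatial trace-free $a$, take half the Hessian of the harmonic function $((R-1)^2-\frac13)\,a(\hat y,\hat y)$. Then
$$\theta_a=-2a+\hat y\otimes a\hat y+a\hat y\otimes\hat y-a(\hat y,\hat y)(dy^2-d\tau^2).$$
* For $a=dy^2$, take $\nabla V$, where $V=(R-8R^{-2})\partial_R$ is a smooth gradient field of divergence $3$. Then $\theta_a=d\tau^2-\hat y\otimes\hat y$.

These tensors solve $PH_a=0$ and satisfy (3.1). They are even under $y\mapsto-y$, while the $\kappa_n$ are odd, so $L_SH_a=0$. ∎

## 4. The approximate solution

Put $m=\max m_j\asymp1/k$, and define $\rho,D,\lambda$ by
$$m=\rho^{2.9},\qquad D=m/\rho^3=\rho^{-0.1},\qquad \lambda=\log(1/\rho).$$
Constants in $\lesssim$ and $O$ depend only on $Y$ and $q$. The symbols $\lessapprox$ and $\tilde O$ also allow a fixed power of $\lambda$. All $o(1)$ terms tend to zero uniformly as $k\to\infty$.

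Let $x=(x_1,\dots,x_k)$ have mutual distances greater than $20\rho$. Put $r_j=d(\cdot,x_j)$ and $B_j=B(x_j,2\rho)$. Fix a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Near $x_j$, write $\chi_s=\chi(r_j/s)$.

Let $g_{S,j}$ be the Schwarzschild metric of mass $m_j$, placed in normal coordinates at $x_j$. The objects of Section 3 are rescaled accordingly, with the tensors $\kappa_{jn}$ kept $L^2$-orthonormal. Over $M=Y\setminus\bigcup B(x_j,m_j/2)$, define
$$g_*=\bar g+d\tau^2,\qquad g_0=g_*+\textstyle\sum_j\chi_\rho\,(g_{S,j}-g_*).$$

Unmarked operators and integrals refer to $g_0$. The $L^2$, $H^1$ and $H^{-1}$ norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_{-1}$. The symbols $\bar\nabla$, $P_*$, $\int_Y$, and so on refer to $g_*$.

Both metrics are diagonal in polar coordinates. Rescaling the frames identifies their tensors isometrically, and we always use this identification. On $B_j$, components, means and constant tensors refer to the radially parallel frame.

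Define
$$r=\min(\rho,r_1,\dots,r_k),\qquad \gamma=\frac m{r^2}\mathbf 1_{\cup B_j},\qquad \zeta=1-\textstyle\sum_j\chi_{2m_j}.$$
On the support of $\zeta$ we have $\nabla=(1+O(r\gamma))\bar\nabla+O(\gamma)$, and the two measures have ratio $1+O(r\gamma)$. These bounds persist under $r\partial$. Also $|\nabla\zeta|\lesssim\gamma\lesssim1/r$, $|\mathrm{Rm}|\lesssim1+\gamma/r$, and
$$\int_{B_j}\gamma\lesssim m\rho,\qquad\int_{B_j}\gamma^2\lesssim m,\qquad\int_{B_j}\gamma/r\lesssim m\lambda .$$

Define $\nu_j$, supported in $\rho\le r_j\le2\rho$, by $\nu_j\,dV_{\bar g}=m_j\Delta_{\mathbb R^3}(\chi_\rho/r_j)\,dy$. It is radial, has size $O(D)$, and has integral $4\pi m_j$. Put
$$\nu=\sum\nu_j,\qquad \nu^+=\sum\frac{4\pi m_j}{|B_j|}\mathbf 1_{B_j}.$$
Let $U$ be the mean-zero solution of $-\bar\Delta U=\nu-1$, and set
$$I(x)=\int_Y|dU|^2,\qquad \eta=(I+m/\rho)^{1/2}.$$
Call $x$ *admissible* if, in addition to the separation above, $I(x)<\lambda m/\rho$. We assume this from now on. Then $\rho^{0.95}\le\eta\lessapprox\rho^{0.95}$.

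**Lemma 3.** *We have $\|\nu^+-1\|_{H^{-1}(Y)}\lesssim\eta$ and $|dU|\lessapprox\rho^{0.32}$. Moreover,*
$$\Big|\int_Y(\nu-1)f\Big|+\Big|\int_Y(\nu^+-1)f\Big|\lessapprox\rho^{0.32}\|df\|_{L^1}.$$

*Proof.* The function $\nu-\nu^+$ has mean zero on each $B_j$. Poincaré's inequality bounds its $H^{-1}$ norm by $CD^{1/2}\rho=C(m/\rho)^{1/2}$.

Split the gradient of the Green function smoothly at distance $s$. This bounds the gradients of the potentials of $\nu-1$ and $\nu^+-1$ by $C(Ds+\eta s^{-3/2})$. Take $s=\rho^{0.42}$, and integrate by parts for the last claim. ∎

For a tensor $h$, let $a_j$ be its mean on $\rho/2<r_j<\rho$. Put $[h]_j=\|\nabla h\|_{B_j}+m^{1/2}|a_j|$.

**Lemma 4.**

(a) $\|(h-\zeta a_j)/r\|_{B_j}\lesssim[h]_j$ *and* $\int_{B_j}\gamma|h|\lesssim m^{1/2}\rho\,[h]_j$.

(b) $\sum m|a_j|^2\lesssim\int_Y\nu^+|\zeta h|^2\lesssim\|h\|^2+o(1)\|h\|_1^2$.

(c) *Each of the following is* $\lesssim\|h\|_1$:
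$$\Big(\sum[h]_j^2\Big)^{1/2},\quad\|\gamma h\|,\quad\|\zeta h\|_{H^1(Y)},\quad\rho^{-1}\!\int\gamma|h|,\quad\Big(\lambda^{-1}\!\int\frac\gamma r|h|^2\Big)^{1/2}.$$

(d) $\big\||\nabla h|\,\varphi\big\|\lesssim\big(\sup r|\nabla h|+\rho^{-1/2}\|h\|_1\big)\|\varphi\|_1$.

*Proof.* Part (a) follows from Hardy's inequality, Poincaré's inequality on the annulus, and the bound $|\nabla(\zeta a_j)|\lesssim\gamma|a_j|$.

It implies $\|\gamma h\|_{B_j}\lesssim[h]_j$. Hence $\|\zeta h\|^2_{H^1(Y)}\lesssim\|h\|_1^2+\int_Y\nu^+|\zeta h|^2$. Apply Lemma 3 to $f=|\zeta h|^2$ and absorb the small term. This gives (b), and (c) follows from (a) and (b).

For (d), subtract from $\varphi$ on each $B_j$ the product of $\zeta$ and its mean, and use (a). Cover the rest of $M$ by $\rho$-balls with bounded overlap, and use Poincaré's inequality for $|\varphi|$ on those. By the $L^6$ Sobolev inequality on $Y$, all the means are $O(\rho^{-1/2}\|\varphi\|_1)$. ∎

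Put $\mathsf E=\bar g-d\tau^2$ and $S=\mathrm{Ric}(g_0)-g_0$. Extend $S$ by $-g_*$ over the removed balls.

**Lemma 5.** *We have $S=(1-\nu)\mathsf E+\sum S_j$, where $S_j$ is supported in $\overline{B_j}$, $|S_j|\lesssim1$ and $|\int_YS_j|\lesssim m^2/\rho$. Consequently,*
$$(S,h)=((1-\nu)\mathsf E,\zeta h)_Y+O(\rho\|h\|_1),\qquad\|S\|_{-1}\lesssim\eta,\qquad\|S*h\|_{-1}\lessapprox\rho^{0.32}\|h\|_1,\tag{4.1}$$
*where $S*h$ is any fixed contraction.*

*Proof.* Note that $\mathrm{Ric}(g_*)-g_*=\mathsf E$. Let $g_1=g_*+\chi_\rho(dy^2+d\tau^2-g_*)$.

Up to $O(\rho^2)$, the bounded tensor $\mathrm{Ric}(g_1)-\mathrm{Ric}(g_*)$ is a constant-coefficient combination of second derivatives of the compactly supported tensor $g_1-g_*$. Its integral is therefore $O(\rho^5)$.

The tensor $\mathrm{Ric}(g_0)-\mathrm{Ric}(g_1)$ vanishes for $r_j\le\rho$. On the annulus it equals $-\nu_j\mathsf E+O(Dm/\rho)$, because the flat linearized Ricci tensor of $2f\mathsf E$ is $-(\Delta f)\mathsf E$. This proves the decomposition.

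Poincaré's inequality now gives, componentwise,
$$\Big|\int_YS_jf\Big|\lesssim\int_{B_j}\rho\,|df|+\rho^{1.8}|f| .\tag{4.2}$$
Together with Lemmas 3 and 4, this yields (4.1). ∎

## 5. The gauge-fixed action and its linearization

Let $\mathfrak k$ be the space of Killing fields of $Y$. Let $\mathfrak p$ be the space of gradients of eigenfunctions with eigenvalue $3$. The scalar spectrum of $Y$ lies in $\{0,3,8,15,\dots\}$, and $\mathfrak p=0$ unless $Y=S^3$.

Let $\mathcal A(g)=-\int(\mathrm{scal}_g-2)$, computed with the measure of $g$. For $\xi\in\mathfrak k\oplus\mathfrak p$, define
$$\mathcal F_x(h,\xi)=\mathcal A(g_0+h)-\mathcal A(g_0)+\tfrac12\|\mathsf Bh-\zeta\xi\|^2-\|\xi_{\mathfrak p}\|_{L^2(Y)}^2+\tfrac14\sum_{j,n}m_j^{-2}(h,\kappa_{jn})^2 .$$
The number $\mathcal A(g_0)$ does not depend on $x$. The $\mathfrak k$-part of $\xi$ will handle the isometries of $Y$ in Section 10. The $\mathfrak p$-part corrects a sign in Lemma 6.

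The Euler–Lagrange equation in $\xi$ has a unique solution $\xi(h)$, which is linear in $h$. Since $\delta^*(\zeta\xi)=\zeta\delta_*^*\xi+O(\gamma|\xi|)$, Lemma 4(c) gives
$$\xi(h)=-\Pi\,\mathsf B_*(\zeta h)+o(1)\|h\|_1,\tag{5.1}$$
where $\Pi$ is the orthogonal projection onto $\mathfrak p$. In particular, $|\xi(h)|\lesssim\|h\|+o(1)\|h\|_1$.

The equation in $h$ is
$$Lh+Q(h)=-2S,\tag{5.2}$$
where
$$L_0h=Ph+\sum m_j^{-2}(h,\kappa_{jn})\kappa_{jn},\qquad Lh=L_0h-2\delta^*(\zeta\xi(h)),$$
$$Q(h)=S*h+\nabla(h*\nabla h)+\nabla h*\nabla h+(1+\mathrm{Rm})*h*h .$$
In the last three terms, the coefficients depend smoothly on $h$. Both $L_0$ and $L$ are symmetric for $(\cdot,\cdot)$. On $r_j\le\rho$, the operator $L_0$ is the rescaled $L_S$.

We will show that $L$ homogenizes to
$$\bar L=\bar P+2\delta_*^*\Pi\mathsf B_*,\qquad\bar P\phi=\bar\nabla^*\bar\nabla\phi+2\mathring\phi-\tfrac12(\operatorname{tr}\phi)g_* .$$

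**Lemma 6.** *The operator $\bar L$ is invertible. If $\int_Yf=0$, then $(f\mathsf E,\bar L^{-1}(f\mathsf E))_Y\asymp\|f\|^2_{H^{-1}}$.*

*Proof.* The operator $\bar P$ is positive on trace-free tensors and acts as $-\bar\Delta-2$ on traces. So it is invertible. For a unit eigenfunction $f$ with eigenvalue $\ell\ge8$,
$$(f\mathsf E,\bar P^{-1}(f\mathsf E))_Y=\frac3{\ell+2}-\frac1{\ell-2}\asymp\frac1\ell .$$

Consider the space of tensors $f_1\bar g+f_2d\tau^2$, where $f_1,f_2$ have eigenvalue $3$. The finite-rank term preserves this space and vanishes on its orthogonal complement. For $\phi=f(a\bar g+b\,d\tau^2)$ with $f$ a unit eigenfunction of eigenvalue $3$,
$$(\bar L\phi,\phi)_Y=\tfrac{15}4(a-b)^2-\tfrac14(3a+b)^2+\tfrac32(a+b)^2=3a^2-6ab+5b^2 .$$
This form is positive definite, which gives both claims on that space. ∎

For a smooth tensor $\phi$ over $Y$, put $\phi_j=\phi(x_j)$ and
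$$p_j=\sup_{B_j}\big(|\phi|+|\bar\nabla\phi|+\rho|\bar\nabla^2\phi|\big),\qquad\|\phi\|_+^2=\|\phi\|^2_{H^1(Y)}+\rho^3\sum p_j^2.$$
Define the corrected test tensor
$$\mathcal T\phi=\zeta\phi+\sum\chi_{\rho/20}\,(H_{\phi_j}-\zeta\phi_j).$$
Lemma 3 gives $\sum m|\phi_j|^2\lesssim\|\phi\|_+^2$. Hence $\|\mathcal T\phi\|_1\lesssim\|\phi\|_+$.

**Lemma 7.** *Outside $\bigcup B_j$ we have $L_0\mathcal T\phi=P_*\phi$. On $B_j$,*
$$L_0\mathcal T\phi=\zeta P_*\phi+\Theta_j\phi_j+O(\gamma p_j),\tag{5.3}$$
*where the matrix function $\Theta_j$ satisfies $|\Theta_j|\lesssim D$ and $\int_{B_j}\Theta_j=4\pi m_j(\bar P-P_*)+O(\rho^3)$. Consequently,*
$$(Lh,\mathcal T\phi)=(\zeta h,\bar L\phi)_Y+o(1)\|h\|_1\|\phi\|_+ .\tag{5.4}$$

*Proof.* Since $|\phi-\phi_j|\lesssim rp_j$, comparing coefficients gives
$$L_0(\zeta(\phi-\phi_j))=\zeta P_*(\phi-\phi_j)+O(\gamma p_j).$$
So (5.3) holds with $\Theta_ja=L_0\big(a+\chi_{\rho/20}(H_a-a)\big)-\zeta P_*a$.

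For $r_j\le\rho/20$, this is $O(|a|)$. Elsewhere, the connection forms of our frame are radial multiples of $\hat y_ad\hat y_b-\hat y_bd\hat y_a$ and $\hat y_ad\tau$. These forms are coclosed, so $\nabla^*\nabla a=O(\gamma^2|a|)$. Thus, for $r_j\ge\rho/20$,
$$\Theta_ja=-m_j\Delta_{\mathbb R^3}(\chi_{\rho/20}\,\theta_a/r_j)-2\mathcal Ra+O(|a|).$$
By (3.1), the first term has integral $4\pi m_j\cdot\frac43\mathring a$.

The integral of the curvature tensor over this annulus is $O(3)$-invariant. It therefore has no Weyl part and is determined by its Ricci contraction. By Lemma 5, that contraction is $-4\pi m_j\mathsf E+O(\rho^3)$.

Since $-\mathsf E=g_*-\mathrm{Ric}(g_*)$, the integral of $\mathcal R$ is $4\pi m_j(\mathcal R_{1/3}-\mathcal R_*)+O(\rho^3)$. Here $\mathcal R_{1/3}$ corresponds to constant curvature $\frac13$. It acts as $-\frac13$ on trace-free tensors and as $1$ on pure traces. As $\frac43+\frac23=2$, we obtain the stated integral of $\Theta_j$.

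To prove (5.4), pair (5.3) with $h$. The $O(\gamma p_j)$ terms and the change of measure contribute
$$O\Big(\sum m^{1/2}\rho\,p_j[h]_j\Big)=o(1)\|h\|_1\|\phi\|_+ .$$
By Lemma 4(a), and because $\rho^3=o(m)$, the $\Theta_j$ terms give $(\nu^+(\bar P-P_*)\phi,\zeta h)_Y$ with the same kind of error. Lemma 3 replaces $\nu^+$ by $1$. Finally, (5.1) and Lemma 4(c) handle the finite-rank term. ∎

**Proposition 8.** *For large $k$, the operator $L$ is invertible and $\|h\|_1\lesssim\|Lh\|_{-1}$.*

*Proof.* We first prove
$$\|h\|_1\lesssim\|Lh\|_{-1}+\|h\|.\tag{5.5}$$
Let $f_j$ be the norm of $L_0h$ as a functional on $\dot H^1$ tensors supported in $r_j\le\rho$. Then $\sum f_j^2\lesssim\|L_0h\|_{-1}^2$.

On that region, $v=h-H_{a_j}$ satisfies $\|\nabla v\|+\|v/r\|\lesssim[h]_j$. Choose a logarithmic cutoff $\vartheta$, equal to $1$ for $r_j\le\sqrt{m\rho}$ and to $0$ for $r_j\ge\rho$, with $|\nabla\vartheta|\lesssim1/(\lambda r)$. Lemma 2 and Hardy's inequality give $\|\vartheta v/r\|\lesssim f_j+[h]_j/\lambda$.

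Since $r\gamma=o(1)$ where $\vartheta\ne1$, summing over $j$ and using Lemma 4(b) gives
$$\|\gamma h\|+\Big(\sum m|a_j|^2\Big)^{1/2}\lesssim J:=\|L_0h\|_{-1}+\|h\|+o(1)\|h\|_1 .$$

On $r_j\le\rho$, the metric is Ricci-flat, so $\mathcal R$ has zero spherical means. Hence
$$\Big|\int_{r_j\le\rho}\langle\mathcal Rh,h\rangle\Big|=\Big|\int_{r_j\le\rho}\langle\mathcal R(h+\zeta a_j),h-\zeta a_j\rangle\Big|\lesssim\big(\|\gamma h\|_{B_j}+m^{1/2}|a_j|\big)[h]_j .$$
Elsewhere $|\mathcal R|\lesssim1+\nu^+$. Taking the ordinary $L^2$ product of $L_0h$ with $h$ now gives $\|h\|_1^2\lesssim J\|h\|_1$. With (5.1), this proves (5.5).

Suppose that $\|h\|_1=1$ and $\|Lh\|_{-1}\to0$ along a sequence with $k\to\infty$. By (5.4), every weak $H^1$ limit of $\zeta h$ lies in $\ker\bar L=0$. Rellich's theorem and Lemma 4(c) give $\|h\|\to0$, contradicting (5.5). Finally, $L$ has index zero, so it is invertible. ∎

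We also need pointwise norms. Let $|\cdot|_{l,\alpha}$ be the scale-invariant local Hölder norm at scale $r/100$, with $\tau$ unwrapped away from the horizons. Put $w=(m/r)^{1/2}+(r/\rho)^{1/2}$ and
$$\|h\|_w=\sup|h|+\sup\frac rw|\nabla h|_{1,\alpha},\qquad\|f\|_w'=\sup\frac{r^2}w|f|_{0,\alpha},\qquad\mathrm{av}(h)=\sup_z\rho^{-3}\!\int_{B(z,\rho)}|\zeta h| .$$

**Lemma 9.** $\|h\|_w\lesssim\|Lh\|_w'+\mathrm{av}(h)+\rho\|h\|_1$.

*Proof.* Since $\|(L-L_0)h\|_w'\lesssim\rho\|h\|_1$, it suffices to bound $\|h\|_w$ when $\|L_0h\|_w'+\mathrm{av}(h)=1$. On $r\ge\rho/4$, use interior Schauder estimates.

Near $x_j$, write $L_S(\chi_{\rho/2}h)=f_1+f_2$ according to the two summands of $w$. Lemma 2 gives solutions of $L_Sh_i=f_i$ with
$$|h_1|_{2,\alpha}\lesssim(m/r_j)^{1/2},\qquad|h_2|_{2,\alpha}\lesssim(r_j/\rho)^{1/2}.$$
It also gives $\chi_{\rho/2}h-h_1-h_2=H_a$ for some $a$. Evaluating at $r_j=\rho$ shows $|a|\lesssim1$. ∎

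## 6. Reduction to the positions

**Proposition 10.** *For every admissible $x$, equation (5.2) has a smooth solution $h=h_x$, depending smoothly on $x$, with*
$$\|h\|_1+|\xi(h)|\lesssim\eta,\qquad\|h\|_w\lesssim\rho^{-1/2}\eta\lessapprox\rho^{0.45}.$$
*The function $F(x)=-\mathcal F_x(h_x,\xi(h_x))$ satisfies, for some $c,C>0$,*
$$cI(x)-Cm/\rho\le F(x)\le C\big(I(x)+m/\rho\big).\tag{6.1}$$

*Proof.* Use the norms
$$\|h\|_{\mathcal X}=\|h\|_w+\rho^{-1/2}\|h\|_1,\qquad\|f\|_{\mathcal Y}=\|f\|_w'+\rho^{-1/2}\|f\|_{-1}.$$
Sobolev's inequality gives $\mathrm{av}(h)\lesssim\rho^{-1/2}\|h\|_1$. By Proposition 8 and Lemma 9, the map $L^{-1}:\mathcal Y\to\mathcal X$ is uniformly bounded. Also $\|S\|_w'\lesssim m/\rho$, so $\|S\|_{\mathcal Y}\lesssim\rho^{-1/2}\eta$.

For small $h$ and $h'$,
$$\|Q(h)-Q(h')\|_{\mathcal Y}\lessapprox\big(\rho^{0.32}+\|h\|_{\mathcal X}+\|h'\|_{\mathcal X}\big)\|h-h'\|_{\mathcal X}.$$
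The Hölder part follows from $w\lesssim1$ and $r^2(1+|\mathrm{Rm}|)\lesssim w$. For the $H^{-1}$ part, treat the four terms of $Q$ by (4.1), integration by parts, Lemma 4(d) and Lemma 4(c), respectively.

The contraction principle in the ball of radius $\rho^{0.4}$ gives a unique solution there, with the stated bounds. It is smooth by elliptic regularity. Nearby configurations are identified by diffeomorphisms of $Y$ that are isometries on the $B_j$. The implicit function theorem then gives smooth dependence on $x$.

We have $\|Q(sh)\|_{-1}=o(\eta)$ for $0\le s\le1$. Expanding the action and using (5.2) gives
$$F=-\tfrac12(S,h)+o(\eta^2).$$

Let $\phi=\bar L^{-1}((1-\nu)\mathsf E)$. Interior estimates give $p_j\lesssim\rho^{-3/2}\|\phi\|_{H^1(B(x_j,3\rho))}+D\rho$, and hence $\|\phi\|_+\lesssim\eta$. By (4.1), (5.4) and (5.2), the following hold modulo $o(\eta^2)$:
$$(S,h)\equiv(\zeta h,\bar L\phi)_Y\equiv(Lh,\mathcal T\phi)\equiv-2(S,\mathcal T\phi)\equiv-2((1-\nu)\mathsf E,\phi)_Y .$$
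Lemma 6 now gives (6.1). ∎

## 7. The solution is Newtonian between the holes

A neighbouring hole at distance $\rho$ produces a field of size $m/\rho^2=\rho^{0.9}$. We need to know $\nabla h$ more accurately than that.

**Proposition 11.** *We have $\sup|h|\lessapprox\rho^{0.74}$, and $\rho^{-3/2}\|\nabla h\|_{B(z,\rho)}\lessapprox\rho^{0.32}$ for all $z$. On $\{r\ge\rho/4\}$,*
$$|\bar\nabla h-2\,dU\otimes\mathsf E|\lessapprox\rho^{0.95}.$$

*Proof.* Put
$$t=\sup|h|,\qquad A=\rho^{0.32}+\sup_z\rho^{-3/2}\|\nabla h\|_{B(z,\rho)},\qquad s=\rho+(\rho^{0.95}/A)^{2/3},\qquad\mu=sA .$$
Proposition 10 gives $A\lessapprox\rho^{-0.55}$ and $t,\mu\lessapprox\rho^{0.45}$.

*Step 1: preliminary bounds.* The mean of $|\bar\nabla(\zeta h)|$ on any ball of radius at least $\rho$ is $O(A)$. Comparing means on dyadic balls, from radius $\rho$ to radius $s$, gives
$$\mathrm{av}(h)\lesssim sA+s^{-1/2}\eta\lessapprox\mu .$$
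Since $\|Q(h)\|_w'=o(1)\|h\|_w$, Lemma 9 yields $t\lessapprox\mu$.

Next, regard (5.2) as a linear equation with coefficients controlled by $\|h\|_w$. Interior estimates for $h$ minus its local mean give
$$|\nabla h|+\rho|\nabla^2h|\lesssim A+D\rho\lesssim A\qquad\text{on }\{r\ge\rho/8\}.$$

*Step 2: Green's formula.* Let $\mathsf D=\bar\nabla^*\bar\nabla+1$ and $v=\zeta h-2U\mathsf E$. Then
$$\mathsf Dv=\mathsf D(\zeta h)+2(1-\nu)\mathsf E-2U\mathsf E .$$
Fix $z$ with $r(z)\ge\rho/4$. Each component of $\bar\nabla v(z)$ equals $(\mathsf Dv,\phi)_Y$, where $\phi$ is a derivative of the Green kernel of $\mathsf D$. It satisfies $|\bar\nabla^l\phi|\lesssim d(z,\cdot)^{-2-l}$.

Put $d=d(z,\cdot)+\rho$. Split $\phi=\phi'+\phi''$, where $\phi'$ is supported in $B(z,\rho/8)$ and $|\bar\nabla^l\phi''|\lesssim d^{-2-l}$.

On the support of $\phi'$, equation (5.2) and Step 1 give $|\mathsf Dv|\lesssim tA/\rho+A^2+1$. So $\phi'$ contributes $\tilde O(\mu A+\rho)$.

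For $\phi''$, use (5.3) and test (5.2) against $\mathcal T\phi''$. We have
$$|\mathcal T\phi''|\lesssim d^{-2},\qquad|\nabla\mathcal T\phi''|\lesssim d^{-3}+\gamma d^{-2}.$$
By (4.2), $(S,\mathcal T\phi'')=((1-\nu)\mathsf E,\phi'')_Y+O(\rho\lambda)$. The source terms therefore cancel, leaving
$$|(\mathsf Dv,\phi'')_Y|\lesssim\rho\lambda+\eta+\int\frac{t(|\nabla h|+\gamma)}{d^3}+\int\frac{|\nabla h|^2+t^2(1+\gamma/r)}{d^2}+\int\frac{(1+\nu^+)|h|}{d^2}.$$
Here $\eta$ accounts for the terms containing $\xi$ and $U$. We bound the three integrals in turn.

* The first is $O(tA\lambda)$.
* Splitting the second at $d=s$ bounds it by $C(A^2s+\eta^2s^{-2}+t^2D\lambda)\lessapprox\mu A$.
* In the third, the regions $d\le\rho^{0.45}$ and $\zeta\ne1$ contribute $O(Dt\rho^{0.45})=O(tA)$. The remainder is at most $C\int_Y(1+\nu^+)f$, where $f=|\zeta h|(d+\rho^{0.45})^{-2}$. Sobolev's and Hardy's inequalities give $\int_Yf\lesssim\eta$ and $\|f\|_{H^1}\lesssim\rho^{-0.9}\eta$. By Lemma 3, the remainder is $O(\eta+\rho^{-0.9}\eta^2)=O(\eta)$.

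We conclude that
$$|\bar\nabla h-2\,dU\otimes\mathsf E|\lessapprox\rho^{0.95}+\mu A\qquad\text{on }\{r\ge\rho/4\}.\tag{7.1}$$

*Step 3: closing the estimate.* Let $A'=\sup_{r\ge\rho/4}|\bar\nabla h|$. By (7.1) and Lemma 3, $A'\lessapprox\rho^{0.32}+\mu A$.

Apply the $\dot H^1$ estimate of Lemma 2 to $\chi_{\rho/4}(h-H_{a_j})$. The commutator, $S$ and $\xi$ contribute $O(\rho^{3/2}(A'+\rho))$. By Hardy's inequality, $Q(h)$ contributes $O(\|h\|_w\|\nabla h\|_{B_j}+m^{1/2}t)$. Also $\|\nabla H_{a_j}\|\lesssim m^{1/2}t$. Hence
$$A\lesssim\rho^{0.32}+A'+D^{1/2}t+o(1)A .$$
Absorbing the small multiples of $A$ gives $A\lessapprox\rho^{0.32}$. Then $t\lessapprox\mu\lessapprox\rho^{0.74}$ and $\mu A\lessapprox\rho^{1.06}$. Now (7.1) finishes the proof. ∎

## 8. The force on one black hole

Let $G$ be the mean-zero Green function of $-\bar\Delta$. Put
$$\Psi_i=4\pi\sum_{j\ne i}m_jG(\cdot,x_j).$$
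Separation of the centres gives
$$|\bar\nabla^2\Psi_i|\lesssim D\lambda\qquad\text{at distance at least }\rho\text{ from all }x_j,\ j\ne i.\tag{8.1}$$

**Proposition 12.** *With $b=|d\Psi_i(x_i)|+\rho^{0.9}$,*
$$\partial_{x_i}F=16\pi m_i\,d\Psi_i(x_i)+\tilde O(\rho^{0.05}\,m\,b).$$

*Proof.* We express the force as a flux, in the manner of Einstein, Infeld and Hoffmann. The permitted error is $\tilde O(\rho^{2.95}b)$.

Let $U_i$ be the potential of $\nu_i$. By the mean value property, $U-\Psi_i-U_i$ is constant on $B(x_i,6\rho)$. The function $U_i$ is radial up to $O(m)$ in $C^1$, and $|dU_i|\lesssim\rho^{0.9}$. In particular, $b\lessapprox\rho^{0.32}$.

On the annulus $3\rho\le r_i\le6\rho$, Proposition 11 and (8.1) give, in normal coordinates,
$$\nabla h=p^0+\tilde O(\rho^{0.9}),\qquad h=h^0+\tilde O(\rho b).\tag{8.2}$$
Here $p^0$ and $h^0$ are constant, with $|p^0|\lesssim b$ and $|h^0|\lessapprox\rho^{0.74}$.

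Let $W$ be the local Killing field with $W(x_i)=e$ and $\bar\nabla W(x_i)=0$, where $|e|=1$. Move $x_i$ by its flow $\Phi_s$. Since $(h,\xi)$ is a critical point of $\mathcal F_x$, we may compute $dF$ along any smooth family through it. Keep $\xi$ fixed, write $\chi=\chi_{3\rho}$, and take
$$h_s=\chi\,(\Phi_s)_*h+(1-\chi)h .$$

First omit the terms containing $\xi$. Where $g_0=g_*$, the integrand of $\mathcal F$ equals, modulo a divergence, an isometry-invariant first-order Lagrangian
$$\mathscr L=\mathscr L_0(h)+\mathscr L_2(h)[\nabla h,\nabla h],\qquad\mathscr L_2(0)[\nabla h,\nabla h]=\tfrac14|\nabla h|^2-\tfrac18|d\operatorname{tr}h|^2 .$$
The inner region moves isometrically. So the derivative of the action is the Noether flux
$$\int_Y\partial_a\chi\,\Big(\mathscr LW^a-\frac{\partial\mathscr L}{\partial(\nabla_ah)}\cdot\mathcal L_Wh\Big).\tag{8.3}$$

The same calculation applies to the terms containing $\xi$, with an additional bulk term from $\mathcal L_W\xi$. Their total is
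$$\lessapprox|\xi|\Big(\rho^2(b+|\xi|)+\int_{r_i\le6\rho}(|\nabla h|+|\xi|)\Big)\lessapprox\rho^{2.95}b .$$

Since $\int_YW\chi=0$, the contribution of $\mathscr L_0$ to (8.3) is $\tilde O(\rho^3b)$. In the quadratic part we make three replacements.

1. Replace $\bar g$ by $dy^2$, $W$ by $e$, $\mathcal L_Wh$ by $\nabla_eh$, and $\mathscr L_2(h)$ by $\mathscr L_2(h^0)$. The error is $\tilde O(\rho^3b)$.
2. Replace $\mathscr L_2(h^0)$ by $\mathscr L_2(0)$. The term quadratic in $p^0$ integrates to zero, so by (8.2) the error is $\tilde O(\rho^2|h^0|\,b\,\rho^{0.9})$.
3. Replace $\nabla h$ by $2\,dU\otimes\mathsf E$. By Proposition 11, the error is $\tilde O(\rho^{2.95}b)$.

After restoring $\bar g$ and $W$, what remains is
$$\int_Y\big\langle d\chi,\ 2|dU|^2W-4(WU)\,dU\big\rangle=4\int_Y\chi\,(WU)\,\bar\Delta U=4\int_Y\chi\,(1-\nu_i)\,WU .$$
We have $\int_Y\chi\,WU=\tilde O(\rho^3b)$, and $\int_Y\nu_iWU_i=O(m^2)$ by symmetry. Since $W\Psi_i$ is harmonic on $B_i$, we also have $\int_Y\nu_iW\Psi_i=4\pi m_iW\Psi_i(x_i)$. Recalling that $F=-\mathcal F$ gives the result. ∎

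## 9. A balanced configuration

**Lemma 13.** *Let $\Psi$ be a sum of some of the functions $4\pi m_jG(\cdot,x_j)$, including the one with index $l$. Suppose $0<d(y,x_l)\le s\le200\rho$. Then some $y'$ with $d(y',x_l)=s$ satisfies*
$$\Psi(y')\le\Psi(y)-m_l\Big(\frac1{d(y,x_l)}-\frac1s\Big)+C\rho^2 .$$

*Proof.* The function $\Psi-4\pi m_lG(\cdot,x_l)-r_l^2$ is superharmonic on $B(x_l,s)$. Apply the minimum principle, and use $4\pi G(\cdot,x_l)=1/r_l+O(1)$. ∎

Note that $\rho^2=o(m/\rho)$.

**Proposition 14.** *The function $F$ has an admissible critical point.*

*Proof.* Let $\mathcal C$ be the compact set of configurations with mutual distances at least $100\rho$ and with $I\le\frac12\lambda m/\rho$.

We first construct a competitor. Choose the points successively, each one minimizing the potential $4\pi\sum m_jG(\cdot,x_j)$ of its predecessors. By Lemma 13, their mutual distances exceed $100\rho$. Each minimum value is nonpositive, so
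$$I=16\pi^2\sum_{i\ne j}m_im_j\big(G(x_i,x_j)+O(\rho^2)\big)+O(km^2/\rho)\le Cm/\rho .$$
Thus $\mathcal C$ is nonempty. By (6.1), a minimizer $x$ of $F$ on $\mathcal C$ has $I(x)\lesssim m/\rho$. So the constraint on $I$ is inactive.

Fix $i$, and let
$$\Omega=\{y:\ d(y,x_j)\ge30\rho\text{ for all }j\ne i\}.$$
Moving $x_i$ to $y\in\Omega$ changes $I^{1/2}$ by $O(m\rho^{-1/2})$. The new configuration is therefore admissible and still has $I\lesssim m/\rho$. Call its reduced action $F_i(y)$.

*Claim: every minimizer $y$ of $F_i$ on $\Omega$ has $d(y,x_l)>100\rho$ for all $l\ne i$.*

Suppose instead that $d(y,x_l)\le100\rho$, and put $b_0=|d\Psi_i(y)|$. Any $y'\in\Omega$ within $400\rho$ of $y$ can be joined to $y$ by a path in $\Omega$ of length $O(\rho)$. Proposition 12 and (8.1) give
$$\frac{F_i(y')-F_i(y)}{16\pi m_i}=\Psi_i(y')-\Psi_i(y)+\tilde O\big(\rho^{1.05}(b_0+\rho^{0.9})\big).\tag{9.1}$$

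If $b_0\le\lambda^2\rho^{0.9}$, apply Lemma 13 with $s=200\rho$. If the resulting point lies in an excluded ball, apply the lemma again in that ball, with $s=30\rho$. We obtain $y'\in\Omega$ with $\Psi_i(y')\le\Psi_i(y)-c\rho^{1.9}$. The error in (9.1) is only $\tilde O(\rho^{1.95})$.

If $b_0>\lambda^2\rho^{0.9}$, move a distance $100\rho$ in the direction $-\bar\nabla\Psi_i(y)$. Then move at most $30\rho$ to reach a point $y'\in\Omega$. By (8.1), $\Psi_i(y')\le\Psi_i(y)-50\rho\,b_0$.

In both cases $F_i(y')<F_i(y)$, a contradiction. This proves the claim.

A minimizer of $F_i$ therefore gives a configuration in $\mathcal C$. It follows that $x_i$ itself minimizes $F_i$, so the claim applies to $x_i$. Hence $x$ is an interior point of $\mathcal C$, and $dF(x)=0$. ∎

## 10. Critical points are Einstein

**Proposition 15.** *If $dF(x)=0$ and $k$ is large, then $g=g_0+h_x$ satisfies $\mathrm{Ric}(g)=g$.*

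*Proof.* Put
$$\omega=\mathsf Bh-\zeta\xi,\qquad c_{jn}=\tfrac12m_j^{-2}(h,\kappa_{jn}),\qquad T=\delta^*\omega+\sum c_{jn}\kappa_{jn},\qquad N=\|\omega\|_1+|c|,$$
where $|c|$ is the Euclidean norm. The Euler–Lagrange equations say that $d\mathcal A_g=-(T,\cdot)$ and $\omega\perp\zeta\mathfrak k$. It suffices to prove $N=0$. We use two kinds of variation.

*Diffeomorphisms.* Invariance of $\mathcal A$ gives $(T,\mathcal L_Vg)=0$ for every smooth $V$. By Lemma 4(d) and Proposition 10, $\|\mathcal L_Vh\|=o(1)\|V\|_1$. Therefore
$$(T,\mathcal L_Vg_0)=o(1)\,N\|V\|_1 .\tag{10.1}$$

*Motions of the holes.* Given vectors $e_j\in T_{x_j}Y$, let $W_j$ be the corresponding local Killing fields, as in Section 8. Let $Z=\mathcal L_{\zeta W_j}g_0$ on $B_j$, and let $Z=0$ elsewhere. This tensor is smooth, and $|Z|+r|\nabla Z|\lesssim\gamma|e_j|$.

Move both $x$ and $g$ by the flow of $\sum(1-\zeta)W_j$, keeping $\xi$ fixed. The derivative of $\mathcal F$ is zero, since $dF(x)=0$. After pulling back by the flow, only the term $\frac12\|\mathsf Bh-\zeta\xi\|^2$ varies. The reference metric varies by $-Z$, and $\zeta\xi$ varies by $O(\gamma|e_j||\xi|)$. Thus
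$$0=\int\langle\omega,\mathsf BZ\rangle+\int\omega*\big(h*\nabla Z+\nabla h*Z+\omega*Z+O(\gamma|e_j||\xi|)\big).$$
Integrate the $\nabla Z$ term by parts. Use $|\omega|\lesssim|\nabla h|+|\xi|$ and Lemma 4(d). Since $Z$ vanishes on the supports of the $\kappa_{jn}$, we obtain
$$(T,Z)=o(1)\,N\Big(\sum m|e_j|^2\Big)^{1/2}.\tag{10.2}$$

*Step 1: controlling $c$.* Take $e_j=m^{-1/2}(c_{j1},c_{j2},c_{j3})$ and
$$V=\sum\chi_{\rho/2}\,(\nabla f_{e_j}-\zeta W_j).$$
Then $\|V\|_1\lesssim|c|$. The tensor $v=\mathcal L_Vg_0+Z$ equals $2K_{e_j}$ on $r_j\le\rho/2$. So $\mathsf Bv$ is supported in $\rho/2\le r_j\le2\rho$, where it is $O(D|e_j|)$. Also $\sum c_{jn}(\kappa_{jn},v)\asymp|c|^2$.

Adding (10.1) and (10.2), and using Lemma 4(b), gives
$$|c|\lesssim\Big(\int_Y\nu^+|\zeta\omega|^2\Big)^{1/2}+o(1)N\lesssim\|\omega\|+o(1)N .$$

*Step 2: controlling $\nabla\omega$.* Take $V=\omega$ in (10.1). By (2.1),
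$$\|\nabla\omega\|^2\lesssim\int_Y(1+\nu^+)|\zeta\omega|^2+|c|N+o(1)N^2 .$$
With Step 1 and Lemma 4(b), this gives $N\lesssim\|\omega\|$.

*Step 3: passing to the limit.* Suppose that $N\ne0$ along a sequence with $k\to\infty$. A subsequence of $\zeta\omega/\|\omega\|$ converges weakly in $H^1(Y)$ to some $\bar\omega$. This limit has unit $L^2$ norm and is orthogonal to $\mathfrak k$.

Fix a smooth vector field $W$ on $Y$. Take $V=\zeta W$ and $e_j=W(x_j)$. Since $W-W_j=O(r)$ on $B_j$,
$$\mathcal L_Vg_0-Z=\zeta\mathcal L_W\bar g+O(r\gamma).$$
This tensor vanishes on the supports of the $\kappa_{jn}$, and $\|r\gamma\|\to0$. So (10.1), (10.2) and Lemma 4(c) give $(\delta_*^*\bar\omega,\mathcal L_W\bar g)_Y=0$ for all $W$.

By (2.1), $\bar\nabla^*\bar\nabla\bar\omega=2\bar\omega$. Thus $\bar\omega$ has Hodge eigenvalue $4$. Since $4$ is not a scalar eigenvalue, $\operatorname{div}\bar\omega=0$. Taking $W=\bar\omega$ now shows that $\bar\omega$ is Killing, a contradiction. ∎

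## 11. Proofs of the theorems

*Proof of Theorem A.* Propositions 14 and 15 give a smooth invariant Einstein metric $g=\mathsf g+u^2d\tau^2$. This is a static triple with the required surface gravities. Item 3 follows from Lemma 3, the definition of $g_0$, and $\sup|h|\to0$.

For item 2, pass to the universal cover. Lemmas 3 and 4 and the bounds on $h$ still hold there. The isometry group is a compact Lie group. It preserves $u$, which is the first Dirichlet eigenfunction. If it were infinite, $g$ would have a nonzero invariant Killing field $V$.

Suppose this happens along a sequence with $k\to\infty$, and normalize $\|V\|=1$. Bochner's formula for $g$ gives $\int|\nabla^gV|^2=\int|V|^2$. By Lemma 4(d), $\|\nabla V\|\to1$.

By Lemma 4(c), a subsequence of $\zeta V$ converges weakly in $H^1$ to a Killing field $\bar V$ of the unit sphere. It satisfies $\int|\bar V|^2=1$ and $\int|\bar\nabla\bar V|^2\le1$. But the unit 3-sphere has Ricci curvature $2$, so Bochner's formula gives $\int|\bar\nabla\bar V|^2=2$. This is a contradiction. ∎

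*Proof of Theorem C.* Take all $m_j$ equal to $m$. The periods of $\tau$ then agree, so $g$ is a smooth Einstein metric on
$$X_k=(M\times S^1)\cup\bigsqcup_{j=1}^k(S^2\times D^2)=\partial(M\times D^2).$$
This manifold has fundamental group $\Gamma$ and Euler characteristic $2k$. For $Y=S^3$, the product $M\times D^2$ is a boundary connected sum of $k-1$ copies of $S^2\times D^3$. Hence $X_k=\#_{k-1}(S^2\times S^2)$.

On the universal cover, decompose the complexified Killing algebra into Fourier modes in $\tau$. A field $V$ in a nonzero mode satisfies
$$|V|\lesssim m\,|\mathcal L_{\partial_\tau}V|\lesssim m\big(|\nabla V|+\gamma|V|\big).$$
Apply Lemma 4(c) and (d) to the invariant function $|V|$, and use Bochner's formula. This gives $\|V\|\lesssim m\|V\|_1\lesssim m\|V\|$, so $V=0$.

In the zero mode, the part that is even under $\tau\mapsto-\tau$ vanishes by the proof of Theorem A. The odd part has the form $f\partial_\tau$, and Killing's equation makes $f$ constant. So the isometry group is one-dimensional.

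Finally, $g$ is $(1+o(1))$-bi-Lipschitz to $g_0$, whose circles have length at most $8\pi m$. The regions $r_j\le\sqrt{m\rho}$ have diameter $o(\rho)$ and lie at least $\rho$ apart. Paths can therefore avoid them at a cost $o(1)$ in length. Outside these regions, $g_0=(1+o(1))g_*$. Hence $X_k\to Y$ in the Gromov–Hausdorff sense. ∎
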